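\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\| #1\|}
\newcommand{\Hh}{\dot H_x^{1/2}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Two times control the $\dot H^{1/2}$-critical NLS]
{The critical norm at two times controls the defocusing $\dot H^{1/2}$-critical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
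For the defocusing $\dot H^{1/2}$-critical nonlinear Schr\"odinger equation in dimensions $d\geq 3$, we bound the scattering size of a solution on any time interval in terms of its $\dot H^{1/2}$-norms at the two endpoints alone. The bound is polynomial for $d\geq4$ and exponential for $d=3$, and no symmetry is assumed. It follows that a solution either scatters or has critical norm tending to infinity at an explicit rate. For $d\geq 4$, the main tool is a new interaction Morawetz inequality that has critical scaling and does not involve the mass.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=F(u):=|u|^pu,\qquad p=\tfrac{4}{d-1},
\end{equation}
in dimensions $d\geq3$. Its scaling symmetry $u\mapsto\lambda^{\frac{d-1}{2}}u(\lambda^2t,\lambda x)$ acts isometrically on $\Hh$, and no conservation law is known to control this norm.

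Kenig and Merle \cite{KM} for $d=3$, and Murphy for $d=4$ \cite{M1} and $d\geq5$ \cite{M2}, showed that solutions in $L_t^\infty\Hh$ are global and scatter. Yu \cite{Yu} later treated $d=2$. These proofs proceed by excluding a minimal counterexample. They need the bound at every time, and they give no explicit estimate. We show here that a bound at two times is enough, and we give the estimate.

Our terminology is as follows.

\begin{definition}[Solution and scattering size]
The \emph{scattering size} of $u:I\times\R^d\to\C$ is
$$S_I(u):=\int_I\int_{\R^d}|u(t,x)|^{\frac{2(d+2)}{d-1}}\,dx\,dt.$$
We call $u$ a \emph{solution} if $u\in C(I;\Hh)$, if $S_J(u)<\infty$ for compact $J\subset I$, and if $u$ satisfies \eqref{nls} in Duhamel form. It \emph{scatters forward} if $\sup I=\infty$ and $e^{-it\Delta}u(t)$ converges in $\Hh$ as $t\to\infty$.
\end{definition}

\begin{theorem}[Control by two times]\label{main}
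Let $d\geq3$, let $u$ solve \eqref{nls} on $I=[t_0,t_1]$, and set
\begin{equation}\label{A}
A:=2+\norm{u(t_0)}_{\Hh}+\norm{u(t_1)}_{\Hh}.
\end{equation}
Then, for some $C=C(d)$,
$$\norm{u}_{L_t^\infty\Hh(I\times\R^d)}+S_I(u)\leq
\begin{cases}A^C&\text{if }d\geq4,\\ \exp(A^C)&\text{if }d=3.\end{cases}$$
\end{theorem}

As the bound is independent of $I$, this contains the $\Hh$-critical theorems of \cite{KM,M1,M2}. It also shows that the unspecified function in the main theorem of \cite{M2} can be taken to be a polynomial. Moreover, boundedness along a single sequence of times implies scattering, and even slow growth may be allowed:

\begin{theorem}[Scattering or divergence]\label{rate}
Let $d\geq3$ and let $u$ solve \eqref{nls} with maximal forward lifespan $[0,T_{max})$. Put $\ell(t)=\log t$ if $T_{max}=\infty$ and $\ell(t)=|\log(T_{max}-t)|$ otherwise. If $u$ does not scatter forward, then for some $c=c(d)>0$ and all $t$ sufficiently close to $T_{max}$,
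$$\norm{u(t)}_{\Hh}\geq\begin{cases}\ell(t)^c&\text{if }d\geq4,\\ (\log\ell(t))^c&\text{if }d=3.\end{cases}$$
\end{theorem}

For the Navier--Stokes equations, the passage from the $\limsup$ of \cite{ESS} to a full limit is due to Seregin \cite{Seregin}, and a quantitative form of \cite{ESS} is due to Tao \cite{Tao}. For radial solutions of dispersive equations, full limits were obtained by Merle and Rapha\"el \cite{MR} (focusing NLS, with a logarithmic rate) and in \cite{DR,DY} (wave equations). Bulut \cite{Bulut} gave quantitative bounds for a radial energy-supercritical NLS.

The polynomial bound rests on the following estimate.

\begin{theorem}[Two-time interaction Morawetz inequality]\label{morawetz}
Let $d\geq4$ and let $u$, $I$, $A$ be as in Theorem \ref{main}. Then
\begin{equation}\label{imi}
\int_I\int_I\iint_{\R^d\times\R^d}\frac{|u(t,x)|^{p+2}\,|u(s,y)|^{p+2}}{|x-y|^2}\,dx\,dy\,dt\,ds\lesssim A^4.
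\end{equation}
\end{theorem}

The Lin--Strauss inequality \cite{LS} has critical scaling for \eqref{nls}, but it singles out an origin. The interaction inequality of \cite{CKSTT} (see also \cite{PV}) is translation invariant, but it requires finite mass and scales like $\dot H_x^{1/4}$. Inequality \eqref{imi} is both critical and translation invariant.

\begin{remark}[Sharpness]
Take $u(0)=\lambda\phi$ with $0\neq\phi\in C_c^\infty$ and $\lambda$ large. Conservation of mass and energy gives $A^2\lesssim\lambda^{2+p/2}$, and shows that a mass $\gtrsim\lambda^2$ stays in a fixed ball on $I=[0,c\lambda^{-p/2}]$. By H\"older, the left side of \eqref{imi} is then $\gtrsim A^4$, and $S_I(u)\gtrsim A^{2(d+1)/d}$. Thus \eqref{imi} is sharp, and for $d\geq4$ only the value of $C$ in Theorem \ref{main} can be improved.
\end{remark}

\begin{remark}[What remains open]
One expects the norm at the single time $t_0$ to suffice; for $d=3$ this question was raised in \cite{KM}. We do not prove this. It has recently been settled for radial data in $d=3$ \cite{CSSWZ}. For general data in $H_x^s$, scattering is known for $s>\frac12$ when $d=3$ \cite{SZ}, and above a larger threshold when $d\geq4$ \cite{MMSZ}.
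\end{remark}

From earlier work on \eqref{nls} we use only the local theory; see \cite{cw,Caz}, together with \cite{KM}, \cite{M1}, \cite{M2} for $d=3$, $d=4$, $d\geq5$, respectively.

\begin{theorem}[Local theory]\label{lwp}
Each datum in $\Hh$ gives rise to a unique maximal-lifespan solution $u$, and $|\nabla|^{1/2}u$ has finite Strichartz norms on compact subintervals of the lifespan. Furthermore:

$\bullet$ If $S_{[0,T_{max})}(u)<\infty$, then $u$ scatters forward.

$\bullet$ If $I\ni t_0$ is a compact subinterval of the lifespan and $u_n(t_0)\to u(t_0)$ in $\Hh$, then the solutions $u_n$ exist on $I$ for large $n$, and $S_I(u_n-u)\to0$.

$\bullet$ Data in $H_x^1$ give rise to global solutions in $C(\R;H_x^1)$.
\end{theorem}

\subsection{Outline of the proof of Theorem \ref{main}}
Morawetz inequalities see the critical norm only through boundary terms, and this is how $A$ enters. In Section \ref{S:mor} we integrate the momentum flux in time. The result is a symmetric tensor on $\R^d$ whose divergence is determined by $u(t_0)$ and $u(t_1)$. Pairing this tensor with itself through its $2\times2$ minors gives \eqref{imi}. The idea of estimating determinants of positive divergence-free tensors comes from Serre's compensated integrability \cite{Serre}. Our tensor is not positive, because it contains the term $\Delta|u|^2$, but for $d\geq4$ this term turns out to contribute with a good sign.

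In Section \ref{S:conc} we bound the number of positions, times and scales at which $u$ concentrates. For $d\geq4$ this follows from \eqref{imi}. For $d=3$ we trace each concentration back to the data, in the spirit of \cite{Bourgain,Tao}.

This weak control cannot be upgraded by the usual interpolation, since we have no bound on $\norm{u(t)}_{\Hh}$ inside $I$. In Section \ref{S:kato} we instead bootstrap the mass at frequency $N$ in balls of radius $N^{-1}+N|J|$, for suitable subintervals $J$. This shows that $|u|^p$ is a small perturbation of $-\Delta$ on $J$ in the sense of Kato \cite{Kato}. Theorems \ref{main} and \ref{rate} are then proved in Sections \ref{S:main} and \ref{S:rate}.

\section{Notation and useful lemmas}

\subsection{Some notation}
Implicit constants and the constants $C$ depend only on $d$, unless indicated by a subscript, and may change from line to line. Since $A\geq2$, they can be absorbed into powers of $A$. We write $D_hg(x)=g(x+h)-g(x)$, so that
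\begin{equation}\label{gagliardo}
\norm{g}_{\Hh}^2\sim\int_{\R^d}\norm{D_hg}_{L_x^2}^2\,\frac{dh}{|h|^{d+1}}.
\end{equation}
For matrices, $T:T'=\sum_{j,k}T_{jk}T'_{jk}$.

\subsection{Basic harmonic analysis}
The letters $K,M,N$ denote elements of $2^{\mathbb Z}$. We write $g_N=P_Ng$ for the usual Littlewood--Paley projection to $N/2\leq|\xi|\leq2N$, and we set $\varphi_N(x):=N^d\langle Nx\rangle^{-2d}$. Then
\begin{equation}\label{phi}
\varphi_M*\varphi_N\lesssim\varphi_M\ \ (M\leq N),\qquad \norm{\varphi_N*g}_{L_x^\infty}\lesssim N^d\sup_y\int_{B(y,1/N)}|g|.
\end{equation}
If $\hat g$ is supported in $|\xi|\lesssim N$, then $g$ is reproduced by a Schwartz kernel at scale $1/N$, so that
\begin{equation}\label{locconst}
|g|^r\lesssim_r\varphi_N*|g|^r\qquad\text{for }r\geq1.
\end{equation}

To estimate Morawetz boundary terms, we use the translation invariant norm
$$\norm{Z}_\M:=\norm{Z}_{L_x^\infty}+\sup_{M\leq N}\big(\tfrac NM\big)^2\big\|\varphi_M*|P_NZ|\big\|_{L_x^\infty}.$$

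\begin{lemma}[Multipliers]\label{mult}
$(i)$ For vector fields $Z$ and $g\in H_x^1$,
$$\Big|\int Z\cdot\bar g\,\nabla g\,dx\Big|\lesssim\norm{Z}_\M\norm{g}_{\Hh}^2.$$

$(ii)$ Let $0\leq m\leq d-2$. Let $k$ be homogeneous of degree $-m$ and smooth away from $0$, and let $\mu$ be a finite, possibly vector-valued, measure with $|\mu|(B(y,\rho))\leq b\rho^m$ for all balls. Then $\norm{k*\mu}_\M\lesssim_k\norm{k*\mu}_{L_x^\infty}+b$.
\end{lemma}

\begin{proof}
For $(i)$, expand the integral into the terms $\int Z\cdot\bar g_M\nabla g_N$. If $M\sim N$, we use $\norm{Z}_{L_x^\infty}$. Otherwise, $Z$ may be replaced by boundedly many pieces $P_KZ$ with $K\sim\max(M,N)$. If $f$ is the factor of lower frequency $L=\min(M,N)$, then \eqref{locconst} gives
$$\norm{fP_KZ}_{L_x^2}^2\lesssim\norm{Z}_{L_x^\infty}\big\|\varphi_L*|P_KZ|\big\|_{L_x^\infty}\norm{f}_{L_x^2}^2\leq\big(\tfrac LK\big)^2\norm{Z}_\M^2\norm{f}_{L_x^2}^2.$$
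In either case the term is $\lesssim\min(M,N)\norm{Z}_\M\norm{g_M}_{L_x^2}\norm{g_N}_{L_x^2}$, and we sum by Schur's test.

For $(ii)$, note that $\hat k$ is smooth away from $0$. Hence $P_1k$ is Schwartz, and $|P_Nk|\lesssim N^{m-d}\varphi_N$ by scaling. Now \eqref{phi} gives $\varphi_M*|P_N(k*\mu)|\lesssim b(M/N)^{d-m}$.
\end{proof}

\subsection{Strichartz and smoothing estimates}
We use the Strichartz estimates, including the endpoint $L_t^2L_x^{2d/(d-2)}$ of \cite{KT}, and the local smoothing estimate \cite{CS}
\begin{equation}\label{ls}
\int_\R\int_{B(y,\rho)}|e^{it\Delta}g_K|^2\,dx\,dt\lesssim\rho K^{-1}\norm{g_K}_{L_x^2}^2.
\end{equation}

\begin{lemma}[Uniformly local Strichartz estimate]\label{uloc}
Suppose that $\hat v(t)$ is supported in $|\xi|\leq2N$ for all $t$ in an interval $J$, and let $\rho=N^{-1}+N|J|$. Then
$$\int_J\int|v|^{4/d}|e^{it\Delta}g|^2\,dx\,dt\lesssim\sup_{t\in J,\,y\in\R^d}\norm{v(t)}_{L_x^2(B(y,\rho))}^{4/d}\,\norm{g}_{L_x^2}^2.$$
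\end{lemma}

\begin{proof}
We may assume that $N=1$ and that the supremum equals $1$. Choose a Schwartz function $\psi\geq0$ with $\psi\geq1$ on $B(0,1)$ and $\hat\psi$ compactly supported, and put $U=\psi*(\varphi_1*|v|^2)^{2/d}$. The function $\varphi_1*|v|^2$ varies by a bounded factor on unit balls, so \eqref{locconst} gives $|v|^{4/d}\lesssim U$. Moreover,
\begin{equation}\label{Uloc}
\sup_{t,y}\norm{U(t)}_{L_x^{d/2}(B(y,\rho))}\lesssim1.
\end{equation}
Decompose $z=e^{it\Delta}g=\sum_Qz_Q$ according to unit cubes $Q$ in frequency. As $\hat U(t)$ has bounded support, $\int U|z|^2\lesssim\sum_Q\int U|z_Q|^2$. It thus suffices to treat one cube. Since \eqref{Uloc} is Galilean invariant, we may take this cube to contain the origin.

Let $\sum_j\chi_j^2=1$ be a smooth partition of unity at scale $\rho=1+|J|$. The errors $e_j=(i\partial_t+\Delta)(\chi_jz)=2\nabla\chi_j\cdot\nabla z+z\Delta\chi_j$ obey
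$$\sum_j\norm{e_j}_{L_t^1L_x^2}^2\lesssim|J|^2\rho^{-2}\norm{g}_{L_x^2}^2\leq\norm{g}_{L_x^2}^2.$$
By Strichartz, $\sum_j\norm{\chi_jz}_{L_t^2L_x^{2d/(d-2)}}^2\lesssim\norm{g}_{L_x^2}^2$. We conclude by H\"older and \eqref{Uloc}.
\end{proof}

The next lemma combines Kato's smooth perturbation argument \cite{Kato} with the decomposition of Christ and Kiselev \cite{CK}.

\begin{lemma}[Smooth perturbations]\label{kato}
Let $\eps>0$, let $\nu$ be a finite non-atomic measure on a compact interval $J$, and let $U\geq0$ satisfy
$$\int_{J'}\int U|e^{it\Delta}g|^2\,dx\,dt\leq\nu(J')^\eps\norm{g}_{L_x^2}^2$$
for all $g$ and all intervals $J'\subset J$. Let $z\in C(J;H_x^1)$ solve $(i\partial_t+\Delta)z=f+e$, where $|f|\leq V|z|$, $0\leq V\leq U$, and $V\in L_t^\infty L_x^{(p+2)/p}$. If $\nu(J)$ is small enough depending on $\eps$, then for any $s\in J$,
$$\norm{z}_{L_t^\infty L_x^2}+\norm{U^{1/2}z}_{L_{t,x}^2}\lesssim\norm{z(s)}_{L_x^2}+\norm{e}_{L_t^1L_x^2}.$$
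\end{lemma}

\begin{proof}
Write $f=U^{1/2}\tilde f$ with $|\tilde f|\leq V^{1/2}|z|$. Then $\tilde f\in L_{t,x}^2$, since $H_x^1\subset L_x^{p+2}$. The operator $E_{J'}g=1_{J'}U^{1/2}e^{it\Delta}g$ from $L_x^2$ to $L_{t,x}^2$ has norm at most $\nu(J')^{\eps/2}$, and $E_{J'}^*\tilde f=\int_{J'}e^{-i\tau\Delta}f(\tau)\,d\tau$.

Bisect $J$ repeatedly into halves of equal $\nu$-measure. For $t>s$,
$$U^{1/2}\int_s^te^{i(t-\tau)\Delta}f(\tau)\,d\tau=\sum_{k\geq1}\ \sum_{(J',J'')}E_{J''}E_{J'}^*(1_{\tau>s}\tilde f),$$
where $(J',J'')$ runs over the pairs of left and right siblings of generation $k$. Indeed, the part of the integral that remains after $k$ generations is $O(2^{-k\eps/2})$ in $L_t^\infty L_x^2$. The $k$th operator is block diagonal, so its norm is at most $2^{-k\eps}\nu(J)^\eps$. The case $t<s$ is symmetric. By Duhamel and Minkowski,
$$\norm{U^{1/2}z}_{L_{t,x}^2}\leq\nu(J)^{\eps/2}\big(\norm{z(s)}_{L_x^2}+\norm{e}_{L_t^1L_x^2}\big)+C_\eps\nu(J)^\eps\norm{\tilde f}_{L_{t,x}^2}.$$
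The last term is finite and can be absorbed, because $|\tilde f|\leq U^{1/2}|z|$. The $L_t^\infty L_x^2$ bound now follows from the bound on $E_{J'}^*$.
\end{proof}

\section{The Morawetz inequalities}\label{S:mor}

Until the end of Section \ref{S:kato}, $u\in C(I;H_x^1)$ is a solution on $I=[t_0,t_1]$ and $A$ is given by \eqref{A}. The extra regularity is removed in Section \ref{S:main}.

Define the following integrable functions on $\R^d$:
$$R=\int_I|u|^2\,dt,\qquad \Theta=\frac{2p}{p+2}\int_I|u|^{p+2}\,dt,\qquad G=4\operatorname{Re}\int_I\nabla u\otimes\nabla\bar u\,dt+\Theta\,\Id.$$
Note that $G\geq\Theta\,\Id\geq0$. Put $H=\Delta R$ and $T=G-H\,\Id$. Integrating the local conservation of momentum over $I$ gives
$$\dv T=-2\operatorname{Im}(\bar u\nabla u)\big|_{t=t_0}^{t=t_1}.$$

In the proofs below we convolve all these functions with a smooth, compactly supported probability density, without changing notation. All their derivatives then lie in $L^1\cap L^\infty$, which justifies the integrations by parts. The bounds do not depend on the mollifier, which is removed by Fatou's lemma. By Lemma \ref{mult}, for the vector fields used below we have
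\begin{equation}\label{test}
\Big|\int\nabla Z:T\,dx\Big|\lesssim A^2\norm{Z}_\M.
\end{equation}
For $x\neq y$, we write
$$z=x-y,\qquad n=z/|z|,\qquad\Pi=\Id-n\otimes n.$$
We first recall the classical estimate, with its dependence on the endpoints.

\begin{proposition}[Lin--Strauss inequality, \cite{LS}]\label{P:LS}
For $d\geq3$, $x\in\R^d$ and $\rho>0$,
\begin{gather}
\int_I\int\frac{|u(t,y)|^{p+2}}{|x-y|}\,dy\,dt\lesssim A^2,\label{LS1}\\
\int_I\int_{B(x,\rho)}|\nabla u|^2+\rho^{-2}|u|^2\,dy\,dt\lesssim A^2\rho.\label{LS2}
\end{gather}
\end{proposition}

\begin{proof}
Apply \eqref{test} to $y\mapsto(y-x)/|y-x|$, whose $\M$-norm is finite by Lemma \ref{mult}$(ii)$ with $m=0$. For $d\geq4$ we have $-\Delta|z|^{-1}=(d-3)|z|^{-3}$, and so
\begin{equation}\label{LS3}
\int\frac{\Pi:G(y)}{|z|}\,dy+\int\frac{R(y)}{|z|^3}\,dy\lesssim A^2\qquad\text{for all }x.
\end{equation}
For $d=3$ the second integral is replaced by $R(x)$. This gives \eqref{LS1} and the bound on $|u|^2$ in \eqref{LS2}. For the gradient, integrate \eqref{LS3} in $x$ over the concentric ball of radius $2\rho$, and use $\int_{|z|\leq\rho}|z|^{-1}\Pi\,dz=c\rho^{d-1}\Id$.
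\end{proof}

\begin{proof}[Proof of Theorem \ref{morawetz} for $H_x^1$ solutions]
Unprimed functions are evaluated at $x$, and primed ones at $y$. For a symmetric tensor $L$, define the vector field
$$Z_L(x)=\int\frac{(\tr L')z-L'z}{|z|^2}\,dy,\qquad\text{and let}\qquad Y(x)=\int\frac{H'z}{|z|^2}\,dy.$$
We will apply \eqref{test} to
$$Z:=Z_G-Y=Z_T+(d-2)Y.$$

\emph{Positivity.} Introduce the symmetric bilinear form
\begin{align*}
Q(L,L')&:=(\Pi:L)(\Pi:L')-(\Pi L\Pi):(\Pi L'\Pi)\\
&=\tr L\tr L'-(n\cdot Ln)\tr L'-(n\cdot L'n)\tr L-L:L'+2Ln\cdot L'n.
\end{align*}
The first expression shows that $Q(L,L')\geq0$ when $L,L'\geq0$, and that $Q(\Id,L')=(d-2)\,\Pi:L'$. In particular,
\begin{equation}\label{Qpos}
Q(G,G')\geq(d-1)(d-2)\Theta\Theta'.
\end{equation}
Differentiating the kernel of $Z_T$ gives
$$\int\nabla Z_T:T\,dx=\iint\frac{\tr T'(\tr T-2n\cdot Tn)-T:T'+2Tn\cdot T'n}{|z|^2}\,dx\,dy.$$
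After symmetrizing in $x$ and $y$, the numerator becomes $Q(T,T')$. Substituting $T=G-H\,\Id$ and using the symmetry again, we get
$$\int\nabla Z_T:T\,dx=\iint\frac{Q(G,G')-2(d-2)H'\,\Pi:G+(d-1)(d-2)HH'}{|z|^2}\,dx\,dy.$$
Similarly, since $\nabla(z/|z|^2)=(2\Pi-\Id)/|z|^2$,
$$\int\nabla Y:T\,dx=\iint\frac{H'\big(2\,\Pi:G-\tr G-(d-2)H\big)}{|z|^2}\,dx\,dy.$$
The terms containing $\Pi:G$ cancel in $Z$, leaving
\begin{equation}\label{identity}
\int\nabla Z:T\,dx=\iint\frac{Q(G,G')+(d-2)\big(HH'-H'\tr G\big)}{|z|^2}\,dx\,dy.
\end{equation}
The contribution of $HH'$ is nonnegative, because $|z|^{-2}$ has positive Fourier transform. So is that of $-H'\tr G$. Indeed,
$$-|z|^{-2}*H=(-\Delta|z|^{-2})*R\geq0,$$
since $-\Delta|z|^{-2}$ equals $2(d-4)|z|^{-4}$ for $d\geq5$ and a positive multiple of the Dirac mass for $d=4$. In view of \eqref{test}, \eqref{Qpos} and \eqref{identity}, it remains to show that $\norm{Z}_\M\lesssim A^2$.

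\emph{The multiplier bound.} As $z/|z|^2=\nabla\log|z|$, we have $Y=(d-2)|z|^{-2}*\nabla R$. Hence $|Y|\lesssim|z|^{-3}*R\lesssim A^2$ by \eqref{LS3}. By Cauchy--Schwarz and \eqref{LS2}, $\int_{B(y,\rho)}|\nabla R|\lesssim A^2\rho^2$. Lemma \ref{mult}$(ii)$ with $m=2$ therefore gives $\norm{Y}_\M\lesssim A^2$.

Next, write
$$Z_G(x)=\int\frac{(\Pi:G')\,n-\Pi G'n}{|z|}\,dy.$$
The first term is $O(A^2)$ by \eqref{LS3}. For the second, fix $x$ and a unit vector $e$, and apply \eqref{test} to the field $\tilde Z(y)=(e\cdot n)n$, which is homogeneous of degree $0$ about $x$. We have
$$\nabla_y\tilde Z:G'=-\frac{(e\cdot n)\,\Pi:G'+e\cdot\Pi G'n}{|z|},\qquad|\Delta\dv\tilde Z|\lesssim|z|^{-3}.$$
Together with \eqref{LS3}, this yields $\big|\int|z|^{-1}e\cdot\Pi G'n\,dy\big|\lesssim A^2$. Thus $\norm{Z_G}_{L_x^\infty}\lesssim A^2$. Finally, $\int_{B(y,\rho)}|G|\lesssim A^2\rho$ by Proposition \ref{P:LS}, so Lemma \ref{mult}$(ii)$ with $m=1$ gives $\norm{Z_G}_\M\lesssim A^2$.
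\end{proof}

\section{Counting concentrations}\label{S:conc}

We measure concentration by the dimensionless quantities
$$a_N(t,x):=N^{-\frac{d-1}{2}}|u_N(t,x)|,\qquad\alpha_N(x):=\sup_{t\in I}a_N(t,x).$$
The goal of this section is the following estimate. Its proof is the only place in the remaining argument where $d=3$ needs separate treatment.

\begin{proposition}\label{count}
There are $r=r(d)>4$ and $C=C(d)\geq1$ such that
$$\sum_NN^d\int\alpha_N^r\,dx+\sum_NN^{d+2}\int_I\int a_N^r\,dx\,dt\leq\Gamma:=\begin{cases}A^C&\text{if }d\geq4,\\ \exp(A^C)&\text{if }d=3.\end{cases}$$
\end{proposition}

For intervals $J\subset I$, let
$$\pi_N(J,x):=N^{1-d}\int_J(\varphi_N*|u|^{p+2})(t,x)\,dt.$$
By \eqref{LS1}, we have $\pi_N\lesssim A^2$.

\begin{lemma}\label{amp}
We have $a_N\lesssim A$, and
\begin{equation}\label{api}
N^2\int_Ja_N^{p+2}\,dt\lesssim\pi_N(J,x),\qquad\int_J|\partial_t(a_N^{p+2})|\,dt\lesssim A^p\pi_N(J,x).
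\end{equation}
\end{lemma}

\begin{proof}
Rescale so that $N=1$, and let $g=(\varphi_1*|u|^{p+2})^{1/(p+2)}$. By H\"older and \eqref{nls}, $|u_1|\lesssim g$ and $|\partial_tu_1|\lesssim g+g^{p+1}$. This gives the first estimate in \eqref{api}, as well as
$$|\partial_t(a_1^{p+2})|\lesssim(1+a_1^p)g^{p+2}.$$
Since $a_1(t_0)\lesssim A$ by Bernstein, we get $\alpha_1^{p+2}\lesssim A^{p+2}+A^2(1+\alpha_1^p)$. Hence $\alpha_1\lesssim A$, and the second estimate in \eqref{api} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count} for $d\geq4$]
Let $r=2(p+2)$ and $\pi_N=\pi_N(I,\cdot)$. As $\sum_NN^{2-d}(\varphi_N*\varphi_N)(z)\lesssim|z|^{-2}$, inequality \eqref{imi} gives $\sum_NN^d\int\pi_N^2\lesssim A^4$. By Lemma \ref{amp},
$$\alpha_N^r\lesssim A^{r-2}a_N(t_0)^2+A^{2p}\pi_N^2,\qquad N^2\int_Ia_N^r\,dt\lesssim\alpha_N^{p+2}\pi_N\leq\alpha_N^r+\pi_N^2.$$
It remains to note that $\sum_NN^d\int a_N(t_0)^2\,dx\lesssim A^2$.
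\end{proof}

\begin{proof}[Proof of Proposition \ref{count} for $d=3$]
For $\zeta=(t,x,N)$, write $a(\zeta)=a_N(t,x)$. Let $a^0(\zeta)$, $t\in\R$, be the same quantity for the free solution $e^{i(t-t_0)\Delta}u(t_0)$. For $\zeta'=(s,y,M)$, set
$$\Lambda(\zeta,\zeta')=\tfrac NM+\tfrac MN+N|x-y|+N|t-s|^{1/2},\qquad\Lambda_+=\Lambda+\frac{1}{N^2|t-s|}.$$
The triangle inequality gives
\begin{equation}\label{submult}
\Lambda(\zeta,\zeta'')\leq\Lambda(\zeta,\zeta')\Lambda(\zeta',\zeta'').
\end{equation}
Let $\eps=\frac1{100}$ and $m(\zeta)=\sup\{\Lambda_+(\zeta,\zeta')^{-\eps}a(\zeta'):t_0\leq s<t\}\lesssim A$.

\emph{Step 1.} We claim that
\begin{equation}\label{causal}
a(\zeta)\leq a^0(\zeta)+CA^3m(\zeta)^{11/10}.
\end{equation}
We may take $N=1$ and $x=0$. The kernels of $e^{i\tau\Delta}P_1$ and $e^{i\tau\Delta}P_1\Delta^{-1}\nabla$ are $O((1+|\tau|+|y|)^{-3/2})$. In Duhamel's formula we apply the first to $F(u)-F(u_{\leq1})$ and the second to $\nabla F(u_{\leq1})$. For dyadic $\tau>0$ and $\rho\geq\max(1,\tau)$, let
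$$E=\{(s,y):s\geq t_0,\ \tau\leq t-s<2\tau,\ |y|\leq\rho\}.$$
By \eqref{LS2} and Minkowski, each of $\nabla u_{\leq1}$, $u_{>1}$ and $Mu_M$ is $O(A\rho^{1/2})$ in $L^2(E)$. Hence
\begin{equation}\label{duh}
a(\zeta)-a^0(\zeta)\lesssim\sum_{\tau,\rho}\rho^{-3/2}\Big(A\rho^{1/2}\norm{u_{\leq1}}_{L^4(E)}^2+\norm{u_{>1}}_{L^3(E)}^3\Big).
\end{equation}
Put $w=\rho+\tau^{-1}$ and $m_M=m(\zeta)w^\eps(M+M^{-1})^\eps$. On $E$ we have $|u_M|\lesssim Mm_M$. Therefore
$$\norm{u_M}_{L^2(E)}^2\lesssim(A^2\rho M^{-2})^{\frac9{10}}(M^2m_M^2\rho^3\tau)^{\frac1{10}}\leq A^2m_M^{\frac15}M^{-\frac85}\rho^{\frac65}\tau^{\frac1{10}},$$
and so
$$\norm{u_M}_{L^3(E)}^3\lesssim A^2m_M^{\frac65}M^{-\frac35}\rho^{\frac65}\tau^{\frac1{10}},\qquad
\norm{u_M}_{L^4(E)}^4\lesssim A^2m_M^{\frac{11}5}M^{\frac25}\rho^{\frac65}\tau^{\frac1{10}}.$$
We sum the $L^3$ norms over $M>1$ and the $L^4$ norms over $M\leq1$. The right side of \eqref{duh} is then at most a constant times
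$$A^3m(\zeta)^{\frac{11}{10}}\sum_{\tau,\rho}w^{2\eps}\big(\rho^{-\frac25}\tau^{\frac1{20}}+\rho^{-\frac3{10}}\tau^{\frac1{10}}\big).$$
This series converges, which proves \eqref{causal}.

\emph{Step 2.} We next show that
\begin{equation}\label{envelope}
a(\zeta)\leq\exp(A^C)\sup_{\zeta'}\Lambda(\zeta,\zeta')^{-\eps}a^0(\zeta').
\end{equation}
By \eqref{causal}, there is $\delta=A^{-C}$ such that $a(\zeta)>2a^0(\zeta)$ implies $m(\zeta)\geq\min\{4a(\zeta),2\delta\}$. Starting from $\zeta_0=\zeta$, we may thus choose points $\zeta_k=(s_k,x_k,1/\lambda_k)$ with $s_{k+1}<s_k$ and
\begin{equation}\label{chain}
a(\zeta_{k+1})\geq\Lambda_+(\zeta_k,\zeta_{k+1})^\eps\min\{2a(\zeta_k),\delta\},
\end{equation}
stopping as soon as $a(\zeta_k)\leq2a^0(\zeta_k)$. If the chain stops before the amplitude reaches $\delta$, then \eqref{envelope} follows from \eqref{submult} and \eqref{chain}.

Otherwise there is a first $j$ with $a(\zeta_j)\geq\delta$, and in the same way
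\begin{equation}\label{first}
a(\zeta_0)\lesssim A\,\Lambda(\zeta_0,\zeta_j)^{-\eps}.
\end{equation}
For $k\geq j$, \eqref{chain} and Lemma \ref{amp} give $a(\zeta_k)\geq\delta$ and $\Lambda_+(\zeta_k,\zeta_{k+1})\leq A^C$. In particular, $J_k=[s_{k+1},s_k]$ has length at least $A^{-C}\lambda_k^2$. By \eqref{api}, for any $x_*\in\R^d$,
$$\delta^4\leq A^C\pi_{1/\lambda_k}(J_k,x_k)\lesssim A^C\,\frac{\lambda_k+|x_k-x_*|}{\lambda_k}\int_{J_k}\int\frac{|u|^4}{|y-x_*|}\,dy\,dt.$$
The $J_k$ do not overlap. Thus \eqref{LS1} shows that whenever $n>j$ and $\zeta_n$ is defined,
\begin{equation}\label{logsum}
\sum_{j\leq k<n}\frac{\lambda_k}{\lambda_k+|x_k-x_*|}\leq A^C.
\end{equation}

Choose $i\in[j,n)$ with $\lambda_i$ minimal, and take $x_*=x_i$. Let $\Sigma_k$ be the sum of the $\lambda_l$ over $l$ between $i$ and $k$, inclusive. Then $\lambda_k+|x_k-x_*|\leq A^C\Sigma_k$. If $k\neq i$ and $k'$ is the neighbor of $k$ in the direction of $i$, then $\Sigma_k\leq A^C\Sigma_{k'}$, and so
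$$\log(\Sigma_k/\Sigma_{k'})\leq\lambda_k/\Sigma_{k'}\leq A^C\lambda_k/\Sigma_k.$$
Summing and using \eqref{logsum}, we obtain $\sum_{j\leq k<n}\lambda_k\leq\exp(A^C)\lambda_i$. This bounds $n-j$, so the chain stops at some $\zeta_n$. It also gives $\Lambda(\zeta_j,\zeta_n)\leq\exp(A^C)$, which is trivial if $n=j$. As $a^0(\zeta_n)\geq\delta/2$, \eqref{envelope} follows from \eqref{submult} and \eqref{first}.

\emph{Step 3.} Let $r=20/\eps$, and let $d\zeta$ denote the measure $\sum_NN^5\,dx\,dt$. The frequency $N$ part of the free solution has spacetime Fourier support in a box of size $O(N^2)\times O(N)^3$. As in \eqref{locconst}, this gives $a^0(\zeta')^r\lesssim\int\Lambda(\zeta',\zeta'')^{-20}a^0(\zeta'')^r\,d\zeta''$. By \eqref{submult} and \eqref{envelope},
$$a(\zeta)^r\leq\exp(A^C)\int\Lambda(\zeta,\zeta'')^{-20}a^0(\zeta'')^r\,d\zeta''.$$
Uniformly in $\zeta''$, we have
$$\int\Lambda(\zeta,\zeta'')^{-20}\,d\zeta+\sum_NN^3\int\sup_t\Lambda(\zeta,\zeta'')^{-20}\,dx\lesssim1.$$
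Finally, $a^0\lesssim A$ and the $L_{t,x}^{10/3}$ Strichartz estimate give $\int(a^0)^r\,d\zeta\lesssim A^r$. The proposition follows.
\end{proof}

\section{Kato smoothing for the potential}\label{S:kato}

For $0<\beta<p$, let $W_\beta:=\sum_NN^2a_N^\beta$. Since $\frac{d-1}2=\frac2p<\frac2\beta$, Lemma \ref{amp} gives
$$|u|\lesssim\sum_NN^{2/p}\min\big\{A,(W_\beta/N^2)^{1/\beta}\big\}\lesssim_\beta A^{1-\beta/p}W_\beta^{1/p}.$$
Therefore
\begin{equation}\label{VW}
|u|^p\lesssim_\beta A^pW_\beta.
\end{equation}
We fix $\sigma=\sigma(d)\in(\frac4d,p)$ and write $W=W_\sigma$. For intervals $J\subset I$, define
\begin{align*}
\nu(J)&:=\sum_NN^{d+2}\int_J\int a_N^r\,dx\,dt,\\
\B(J)&:=\sup_N\ \sup_{t\in J,\,y\in\R^d}N^{1/2}\norm{u_N(t)}_{L_x^2(B(y,N^{-1}+N|J|))}.
\end{align*}
By Proposition \ref{count}, $\nu$ is a non-atomic measure with $\nu(I)\leq\Gamma$. Note that $\B(J)$ increases with $J$, and that $A\leq\Gamma$.

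\begin{lemma}\label{Wsmooth}
There is $\eps=\eps(d)>0$ such that
$$\int_J\int W|e^{it\Delta}g|^2\,dx\,dt\leq(\Gamma+\B(J))^C\nu(J)^\eps\norm{g}_{L_x^2}^2.$$
\end{lemma}

\begin{proof}
Fix $N$ and $K$, and put $\Phi_\beta=\int_J\int N^2a_N^\beta|e^{it\Delta}g_K|^2\,dx\,dt$. As $N^2a_N^{4/d}=|N^{1/2}u_N|^{4/d}$, Lemma \ref{uloc} gives
$$\Phi_{4/d}\lesssim\B(J)^{4/d}\norm{g_K}_{L_x^2}^2.$$
Applying Bernstein to the factor of lower frequency, we get
$$\Phi_r\lesssim\min\{1,(K/N)^d\}\,\nu(J)\norm{g_K}_{L_x^2}^2.$$
Next, $\alpha_N^r\lesssim\varphi_N*\alpha_N^r$ by \eqref{locconst}. Hence \eqref{phi}, \eqref{ls} and Proposition \ref{count} give
$$\Phi_r\lesssim N^2\norm{\alpha_N^r}_{L_x^1}\Big\|\varphi_N*\int_\R|e^{it\Delta}g_K|^2\,dt\Big\|_{L_x^\infty}\lesssim\Gamma\,\frac NK\norm{g_K}_{L_x^2}^2.$$
With $\gamma=\min\{\frac NK,\frac KN\}$, the last two bounds imply $\Phi_r\lesssim(\Gamma\nu(J)\gamma)^{1/2}\norm{g_K}_{L_x^2}^2$. Write $\sigma=(1-\theta)\frac4d+\theta r$ with $0<\theta<1$. By H\"older,
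$$\Phi_\sigma\leq(\Gamma+\B(J))^C(\nu(J)\gamma)^{\theta/2}\norm{g_K}_{L_x^2}^2.$$
The integral in the lemma is at most $\sum_N\big(\sum_K\Phi_\sigma^{1/2}\big)^2$, and Schur's test completes the proof.
\end{proof}

Conversely, the smoothing estimate and \eqref{LS2} together control $\B(J)$. This lets us close a bootstrap.

\begin{proposition}\label{boot}
There is $\eta=\Gamma^{-C}$ such that if $\nu(J)\leq\eta$, then for all $s\in J$ and $h\in\R^d$,
\begin{equation}\label{WD}
\int_J\int W|D_hu|^2\,dx\,dt\lesssim\norm{D_hu(s)}_{L_x^2}^2.
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $\nu(J)\leq\eta$ and also $\B(J)\leq C_1A$, for a constant $C_1$ to be chosen. We claim that if $\eta=\Gamma^{-C}$ with $C=C(d,C_1)$ large, then \eqref{WD} holds and $\B(J)\leq C_0A$, with $C_0$ independent of $C_1$.

We have $|D_hF(u)|\leq V|D_hu|$ with $V=C(|u|^p+|u(\cdot+h)|^p)$. By \eqref{VW}, $V\leq U:=CA^p(W+W(\cdot+h))$. By Lemma \ref{Wsmooth}, $U$ satisfies the hypothesis of Lemma \ref{kato} with the measure $\Gamma^{C'}\nu$, where $C'=C'(d,C_1)$. We choose $\eta$ to make this measure small on $J$. Lemma \ref{kato} with $z=D_hu$ now gives \eqref{WD}.

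We turn to $\B(J)$. Frequencies with $N^2|J|\leq1$ contribute $O(A)$, because $a_N\lesssim A$. So let $N^2|J|>1$ and $\rho=N^{-1}+N|J|\sim N|J|$. Let $\chi$ be a smooth cutoff adapted to $B(y,2\rho)$ and equal to $1$ on $B(y,\rho)$. We apply Lemma \ref{kato} with
$$z=\chi D_hu,\qquad f=\chi D_hF(u),\qquad e=2\nabla\chi\cdot\nabla D_hu+(\Delta\chi)D_hu.$$
Since \eqref{LS2} is uniform in the center,
$$\norm{e}_{L_t^1L_x^2}\lesssim|J|^{1/2}A\rho^{-1/2}\sim AN^{-1/2},\qquad\norm{z}_{L_{t,x}^2}\lesssim|h|A\rho^{1/2}.$$
The second bound provides a time $s\in J$ with $\norm{z(s)}_{L_x^2}\lesssim A|h|N^{1/2}$. Therefore
$$\norm{\chi D_hu}_{L_t^\infty L_x^2(J\times\R^d)}\lesssim AN^{-1/2}(1+N|h|).$$
The kernel of $P_N$ has mean zero, so $u_N=\int N^d\psi(Nh)D_hu\,dh$ for a Schwartz function $\psi$. Thus $\norm{\chi u_N}_{L_t^\infty L_x^2}\lesssim AN^{-1/2}$, and the claim follows.

It remains to remove the assumption on $\B(J)$. If $J',J''$ are the two halves of $J$, then $\B(J)\leq C_2\max\{\B(J'),\B(J'')\}$ with $C_2=C_2(d)$, by a covering argument. We take $C_1=C_2C_0$. All sufficiently short intervals satisfy $\B(J)\leq C_0A$, because for $N^2|J|>1$ we have
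$$N^{1/2}\norm{u_N}_{L_t^\infty L_x^2}\lesssim|J|^{1/4}\norm{\nabla u}_{L_t^\infty L_x^2}.$$
Given $J$ with $\nu(J)\leq\eta$, we bisect it until the pieces are this short. The claim then carries the bound $\B\leq C_0A$ from each generation to its parents, and so to $J$.
\end{proof}

\section{The spacetime bound}\label{S:main}

We prove Theorem \ref{main} together with the same bound for the derivative-free norm used in \cite{M2},
$$\norm{u}_{X(I)}:=\norm{u}_{L_t^qL_x^{p+2}(I\times\R^d)},\qquad q=2(p+2).$$

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $u\in C(I;H_x^1)$. Set
$$\D(t,x)=\int|D_hu(t,x)|^2\,\frac{dh}{|h|^{d+1}},\qquad\mathcal{Q}=\int_I\int|u|^p\D\,dx\,dt,\qquad E=\norm{u}_{L_t^\infty\Hh}^2.$$
From the equation,
$$\Big|\frac{d}{dt}\norm{D_hu}_{L_x^2}^2\Big|\lesssim\int\big(|u|^p+|u(\cdot+h)|^p\big)|D_hu|^2\,dx.$$
We integrate in $t$ and $h$, using \eqref{gagliardo} and the symmetry between $x$ and $x+h$. This gives
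\begin{equation}\label{EQ}
E\lesssim A^2+\mathcal{Q}.
\end{equation}

We have two bounds on $\D$. First, we may split $I$ into at most $1+\Gamma/\eta$ intervals on which Proposition \ref{boot} applies. Integrating \eqref{WD} in $h$, we find
$$\int_I\int W\D\,dx\,dt\leq\Gamma^CE.$$
Second, \eqref{LS2} gives $\int_I\int_{B(y,1/N)}|D_hu|^2\lesssim A^2\min\{|h|^2N^{-1},N^{-3}\}$. By \eqref{phi}, it follows that $\varphi_N*\int_I\D\,dt\lesssim A^2N^{d-2}$. Since $\alpha_N^r\lesssim\varphi_N*\alpha_N^r$, Proposition \ref{count} yields
$$\sum_N\int_I\int N^2\alpha_N^r\,\D\,dx\,dt\lesssim A^2\Gamma.$$

Fix $\beta\in(\sigma,p)$. For any $\lambda>0$ we have $a_N^\beta\leq\lambda^{\beta-\sigma}a_N^\sigma+\lambda^{\beta-r}\alpha_N^r$. Hence, by \eqref{VW},
$$\mathcal{Q}\leq\Gamma^C\big(\lambda^{\beta-\sigma}E+\lambda^{\beta-r}\big).$$
We take $\lambda$ to be a large negative power of $\Gamma$. As $E<\infty$, \eqref{EQ} then gives $E+\mathcal{Q}\leq\Gamma^C$.

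By Sobolev embedding and \eqref{gagliardo},
$$\norm{u}_{L_t^{p+2}L_x^{(p+2)d/(d-1)}}^{p+2}\lesssim\int_I\big\||u|^{1+\frac p2}\big\|_{\Hh}^2\,dt\lesssim\mathcal{Q},\qquad\norm{u}_{L_t^\infty L_x^{2d/(d-1)}}^2\lesssim E.$$
Interpolating, and noting that $\frac{2(d+2)}{d-1}=p+2+\frac p2$, we conclude that
\begin{equation}\label{final}
\norm{u}_{L_t^\infty\Hh}+S_I(u)+\norm{u}_{X(I)}\leq\Gamma^C.
\end{equation}

Now let $u$ be any solution on $I$. Choose $H_x^1$ solutions $u_n$ with $u_n(t_0)\to u(t_0)$ in $\Hh$. By Theorem \ref{lwp}, $S_I(u_n-u)\to0$. The function $D_hu_n$ solves a Schr\"odinger equation with the real-linear potential $\int_0^1F'(u_n+\theta D_hu_n)\,d\theta$. These potentials converge in $L_{t,x}^{(d+2)/2}$, uniformly in $h$. Applying the $L_{t,x}^{2(d+2)/d}$ Strichartz estimate on finitely many subintervals, first to $D_hu_m$ and then to the difference, we get
$$\norm{D_h(u_n-u_m)}_{L_t^\infty L_x^2}\lesssim_u\norm{D_h(u_n-u_m)(t_0)}_{L_x^2}+o(1)\norm{D_hu_m(t_0)}_{L_x^2}$$
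as $n,m\to\infty$, uniformly in $h$. By \eqref{gagliardo}, $u_n\to u$ in $C(I;\Hh)$. In particular, the quantities \eqref{A} converge, and \eqref{final} and \eqref{imi} pass to the limit by Fatou's lemma. This completes the proofs of Theorems \ref{main} and \ref{morawetz}.
\end{proof}

\section{Divergence of the critical norm}\label{S:rate}

\begin{proof}[Proof of Theorem \ref{rate}]
By \eqref{final} on $[0,t]$, it suffices to show that
\begin{equation}\label{Xlower}
\norm{u}_{X([0,t])}^q\gtrsim\ell(t)\qquad\text{for all $t$ close to }T_{max}.
\end{equation}
Note first that $\norm{u}_{X([0,T_{max}))}=\infty$. Indeed, as in \cite[Section 3]{M2}, the fractional chain rule bounds $|\nabla|^{1/2}F(u)$ in $L_t^2L_x^{2d/(d+2)}$ by $\norm{u}_X^p$ times a Strichartz norm of $|\nabla|^{1/2}u$. A finite $X$-norm would therefore give finite scattering size, and $u$ would scatter.

Let $\tau_k=2^k-1$ if $T_{max}=\infty$, and $\tau_k=(1-2^{-k})T_{max}$ otherwise. Put $I_k=[\tau_k,\tau_{k+1}]$ and $x_k=\norm{u}_{X(I_k)}$. With $b=\frac d{d+1}=1-\frac pq$, the dispersive estimate gives
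$$\norm{u(t)}_{L_x^{p+2}}\lesssim\norm{e^{it\Delta}u(0)}_{L_x^{p+2}}+\int_0^t(t-s)^{-b}\norm{u(s)}_{L_x^{p+2}}^{p+1}\,ds.$$
We take the $L_t^q$ norm over $[\tau_n,t']$, where $t'<T_{max}$. For $k\leq n-2$, H\"older bounds the contribution of $s\in I_k$ by
$$\big\|(t-\tau_{k+1})^{-b}\big\|_{L_t^q([\tau_n,T_{max}))}\,|I_k|^{b-\frac1q}x_k^{p+1}\lesssim2^{-(n-k)/q}x_k^{p+1},$$
where we have used $b\geq\frac2q$. For $s\geq\tau_{n-1}$ we use Hardy--Littlewood--Sobolev. With $y_n=\sum_{k<n}2^{-(n-k)/q}x_k^{p+1}$, this gives
$$\norm{u}_{X([\tau_n,t'])}\lesssim\norm{e^{it\Delta}u(0)}_{X([\tau_n,T_{max}))}+y_n+\norm{u}_{X([\tau_n,t'])}^{p+1}.$$

The first term on the right tends to zero as $n\to\infty$, by Strichartz and Sobolev embedding. If $y_n$ were also small, a continuity argument in $t'$ would give $\norm{u}_{X([\tau_n,T_{max}))}<\infty$. Hence $y_n\gtrsim1$ for all large $n$. Summing in $n$ and applying H\"older, we find that for large $n$,
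$$n\lesssim\sum_{k<n}x_k^{p+1}\leq n^{1-\frac{p+1}q}\norm{u}_{X([0,\tau_n])}^{p+1}.$$
Thus $\norm{u}_{X([0,\tau_n])}^q\gtrsim n$. As $\ell(t)\sim n$ on $I_n$ for large $n$, this proves \eqref{Xlower}.
\end{proof}

\end{document}
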